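\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{QU}[prop]{Question}
\numberwithin{equation}{section}

\def\bP{\mathbb P}\def\bQ{\mathbb Q}\def\bZ{\mathbb Z}\def\bC{\mathbb C}
\def\bT{\mathbb T}\def\bG{\mathbb G}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cI{\mathcal I}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\fM{\mathfrak M}\def\fP{\mathfrak P}\def\fS{\mathfrak S}\def\fZ{\mathfrak Z}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\ad}{ad}
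\DeclareMathOperator{\Hom}{Hom}

\title[Hyperk\"ahler fourfolds and generalized theta divisors]
{Hyperk\"ahler fourfolds of square $6$ and generalized theta divisors in genus $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of polarized hyperk\"ahler fourfolds of $K3^{[2]}$-type with square $6$ and divisibility $1$ is unirational. The parametrization comes from curves of genus $4$. For such a curve $C$, we show that the vanishing intersection cohomology of a general theta divisor in $SU_C(2)$ is of $K3$ type, with Hodge numbers $(1,20,1)$, and that every general fourfold in this moduli space has its periods among those of these divisors. As consequences, we obtain the unirationality of the moduli space of Coble type cubics in $\bP^{14}$, of a $2$-torsion cover of the moduli space of cubic fourfolds, and of infinitely many moduli spaces of higher-dimensional hyperk\"ahler manifolds.
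\end{abstract}

\maketitle

\section{Introduction}

Polarized hyperk\"ahler fourfolds of $K3^{[2]}$-type vary in $20$-dimensional families, while Hilbert squares of $K3$ surfaces account for only $19$ parameters. Writing down parameters for the general member of such a family is a central problem of the subject, and it has been solved in very few cases.

Let $\cM_{2d}^{(\gamma)}$ be the moduli space of these fourfolds with a polarization of square $2d$ and divisibility $\gamma$; see \cite{debarre}. Unirational parametrizations are known for $\cM_6^{(2)}$ \cite{BD}, $\cM_{38}^{(2)}$ \cite{IR}, $\cM_2^{(1)}$ \cite{OG} and $\cM_{22}^{(2)}$ \cite{DV}. Only one of the four has divisibility $1$. In the opposite direction, $\cM_{2d}^{(1)}$ is of general type for $d\ge12$ \cite{GHS}; see also \cite{BBBF}. Modular forms provide criteria for uniruledness \cite{BBFW}, but these do not produce parametrizations.

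The next two spaces of divisibility $1$ are $\cM_4^{(1)}$ and $\cM_6^{(1)}$. R\'ios Ortiz, Rojas and Song \cite{RRS} studied their projective models by specializing to Hilbert squares. Together with Piroddi, they then proved that a general member of $\cM_6^{(1)}$ is the singular locus of a unique cubic in $\bP^{14}$, called its \emph{Coble type cubic}, with a similar result in square $4$. They asked for unirational parametrizations of the two moduli spaces \cite[Introduction]{PRRS}. We give one in square $6$.

\begin{thmIntr}\label{thmA}
The moduli space $\cM_6^{(1)}$ is unirational.
\end{thmIntr}

The parameters come from vector bundles on curves. Let $C$ be a non-hyperelliptic curve of genus $4$, and let $Z=SU_C(2)$ be the moduli space of semistable bundles of rank $2$ with trivial determinant. It is a Fano variety of dimension $9$, embedded in $\bP^{15}$ by the determinant line bundle $\cL$ and singular along the Kummer variety $K$ of $C$. The members of $|\cL|$ are the \emph{generalized theta divisors}. We call $\Theta\in|\cL|$ \emph{transversal} if it misses the $256$ singular points of $K$ and is transversal to both $Z\smallsetminus K$ and $K$. Its \emph{vanishing cohomology} is
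\[
V_\Theta=IH^8(Z,\bQ)^\perp\subset IH^8(\Theta,\bQ),
\]
with its intersection form and its pure Hodge structure \cite{saito}.

Let $\cB$ be the moduli space of pairs $(C,\Theta)$, where $C$ has no nontrivial automorphism and $\Theta$ is transversal. It is an open subset of the projectivization of a vector bundle of rank $16$ over an open subset of the moduli space of curves of genus $4$. Hence $\cB$ is smooth and unirational of dimension $24$.

\begin{thmIntr}\label{thmB}
The variation of Hodge structure $V$ on $\cB$ has the following properties.
\begin{enumerate}
\item Its nonzero Hodge numbers are $h^{5,3}=1$, $h^{4,4}=20$ and $h^{3,5}=1$.
\item Its period map is a submersion at every $(C,\Theta)$ such that $C$ has no vanishing thetanull.
\item $V_\Theta$ contains a monodromy invariant lattice isometric to
\[
\Lambda=U^{\oplus2}\oplus E_8^{\oplus2}\oplus\langle2\rangle\oplus\langle6\rangle .
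\]
\end{enumerate}
Consequently, the periods of generalized theta divisors define a dominant rational map $\cB\dashrightarrow\cM_6^{(1)}$.
\end{thmIntr}

Thus for a general $(X,H)\in\cM_6^{(1)}$, there is a $4$-dimensional family of pairs $(C,\Theta)$ such that $H^2(X,\bZ)_{\mathrm{prim}}$ is Hodge isometric to a lattice in $V_\Theta$, up to sign and Tate twist. We stress that $X$ is obtained from $(C,\Theta)$ through the Torelli theorem. We do not obtain its equations, and we do not treat the case of square $4$.

Several other moduli spaces share the period space of $\cM_6^{(1)}$. We write ${}^m\!\cM_{2d}^{(\gamma)}$ for the analogue of $\cM_{2d}^{(\gamma)}$ for $K3^{[m]}$-type.

\begin{corIntr}\label{corC}
The following spaces are unirational.
\begin{enumerate}
\item The moduli space of Coble type cubics in $\bP^{14}$.
\item The moduli space of pairs $(Y,a)$, where $Y$ is a smooth cubic fourfold and $a\in H^4(Y,\bZ)_{\mathrm{prim}}/2$ satisfies $a^2\equiv2\pmod4$. This is an irreducible cover of degree $2^{21}+2^{10}$ of the moduli space of cubic fourfolds.
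\item For coprime integers $r,t$ and $m=r^2+3t^2+1$, a component of ${}^m\!\cM_{6\gamma}^{(\gamma)}$ with $\gamma=m-1$ if $3\nmid r$, and a component of ${}^m\!\cM_{2\gamma}^{(\gamma)}$ with $\gamma=\frac{m-1}3$ if $3\mid r$. This includes the moduli space of eightfolds of square $2$ and divisibility $1$.
\end{enumerate}
\end{corIntr}

The reason to expect Theorem~\ref{thmB} is numerical. A variety of dimension $2k+1$ and index $k$ tends to have hyperplane sections of $K3$ type. The model is $\Gr(3,10)$ \cite{DV}, and \cite{kuznetsov} gives a categorical explanation. The variety $Z$ has dimension $9$ and index $4$, but its singularities prevent a direct use of Griffiths' residue calculus. We therefore work on the Hecke correspondence of Narasimhan and Ramanan \cite{NR}, which is smooth, and follow Green's version of the calculus \cite{green}. We prove the required vanishing theorem with Teleman's method of local cohomology along unstable strata \cite{teleman,TW}. Related vanishing theorems for tensor powers of universal bundles appear in \cite{TT}.

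Rationally, $V_\Theta$ cannot be distinguished from the primitive cohomology of a cubic fourfold. The proof of Theorem~\ref{thmB}(3) therefore needs an integral class, which comes from a linear space $\bP^4\subset Z$ of extensions.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects facts on lattices, on $SU_C(2)$ and on the Hecke correspondence. Section~\ref{sec:vanishing} proves the vanishing theorem. The first two parts of Theorem~\ref{thmB} are proved in Section~\ref{sec:hodge}. The third part, Theorem~\ref{thmA} and Corollary~\ref{corC} are proved in Section~\ref{sec:lattice}. Section~\ref{sec:questions} contains two questions. We work over $\bC$, and cohomology has rational coefficients unless stated otherwise.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lattices and period spaces}\label{sec:periods}
For $(X,H)\in\cM_6^{(1)}$, the lattice $H^\perp\subset H^2(X,\bZ)$ is $\Lambda$ with the opposite form. By the Torelli theorem of Verbitsky and Markman, $\cM_6^{(1)}$ is an open subset of the quotient of the period domain of $\Lambda$ by the group $\widetilde O(\Lambda)$ of isometries acting trivially on $\Lambda^\vee/\Lambda$; see \cite{markman,debarre}.

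The three elements of order two in $\Lambda^\vee/\Lambda\cong\bZ/2\times\bZ/6$ have squares $\frac12,\frac32,0$ modulo $2$, so every isometry fixes them. Hence $O(\Lambda)=\pm\widetilde O(\Lambda)$, and $\cM_6^{(1)}$ is open in the quotient $\cP$ of the period domain by $O(\Lambda)$.

The primitive lattice of a cubic fourfold is $\Lambda_{\mathrm{cub}}=U^{\oplus2}\oplus E_8^{\oplus2}\oplus A_2$. It contains $\Lambda$ with index two. The following description of $\Lambda$ is standard; compare \cite{GHS}.

\begin{lem}\label{lem:index2}
If $a\in\Lambda_{\mathrm{cub}}$ and $a^2\equiv2\pmod4$, then $\Lambda_a=\{y\in\Lambda_{\mathrm{cub}}:(y,a)\in2\bZ\}$ is isometric to $\Lambda$.
\end{lem}
\begin{proof}
Since $\Lambda_{\mathrm{cub}}$ has discriminant $3$ and $a\notin2\Lambda_{\mathrm{cub}}$, there is $y$ with $(y,a)$ odd. The $2$-part of $\Lambda_a^\vee/\Lambda_a$ has nonzero elements $y$, $\frac a2$ and $y+\frac a2$. The first has square $0$, and the other two have squares $\frac12$ and $\frac32$ in some order. The $3$-part is that of $\Lambda_{\mathrm{cub}}$. So $\Lambda_a$ and $\Lambda$ have the same signature and discriminant form, and they are isometric by \cite[Corollary~1.13.3]{nikulin}.
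\end{proof}

\subsection{The moduli space $SU_C(2)$}\label{sec:SU}
Let $C$ be non-hyperelliptic of genus $4$, with Jacobian $J$ and principal polarization $\theta$. Let $\kappa\colon J\to Z$ be the map $M\mapsto M\oplus M^{-1}$, with image $K$. Let $K_0\subset K$ be the image of $J[2]$, and put $Z^s=Z\smallsetminus K$ and $Z^\circ=Z\smallsetminus K_0$. We have $h^0(\cL)=16$ and $\kappa^*\cL=\cO(2\theta)$ \cite{beauville}, and $\cL$ is very ample \cite{BV,vGI}. We write $h=c_1(\cL)$ and $F(m)=F\otimes\cL^m$.

Let $\fM$ be the stack of \emph{all} rank $2$ bundles on $C$ with trivialized determinant. On it, $\cL=\det R\Gamma(E)^{-1}$ and $\omega_\fM=\cL^{-4}$. The central subgroup $\mu_2$ affects neither rational cohomology nor the coherent cohomology considered below, and we do not distinguish a $\mu_2$-gerbe from its base. Luna's slice theorem gives the following analytic local models \cite{laszlo}, which also hold in families.
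\begin{enumerate}
\item[(L1)] Over a point of $K\smallsetminus K_0$, the semistable stack is $[(\bC^4\times\bC^3\times\bC^3)/\bG_m]$, with coordinates $(y,a_+,a_-)$ of weights $(0,1,-1)$. So $Z$ is the product of $\bC^4$ and the cone of matrices $a_+\otimes a_-$.
\item[(L2)] Over a point of $K_0$, it is $[(\mathfrak{sl}_2\otimes\bC^4)/SL_2]$. The maximal ideal of $Z$ is minimally generated by the functions $\operatorname{tr}(A_iA_j)$ for $i\le j$ and $\operatorname{tr}(A_iA_jA_k)$ for $i<j<k$.
\end{enumerate}

The link of the cone in (L1) is an $S^5$-bundle over $\bP^2$. Its integral cohomology is $\bZ$ in degrees $0,2,4,5,7,9$ and zero otherwise. Let $\cI$ be Deligne's integral intersection complex on $Z$, normalized to be $\bZ$ on $Z^s$. If $j$ denotes the inclusion of $Z^s$, then $\cI=\tau_{\le4}Rj_*\bZ$ on $Z^\circ$, and $IH^k(Z,\bZ)=IH^k(Z^\circ,\bZ)$ for $k\le8$.

Let $\varpi\colon\fM^\circ\to Z^\circ$ be the stack of semistable bundles over $Z^\circ$. Its strictly semistable locus has codimension $3$, so
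\begin{equation}\label{eq:ICstack}
\cI_\bQ|_{Z^\circ}=\tau_{\le4}R\varpi_*\bQ .
\end{equation}

A transversal $\Theta$ is locally the product of $\bC^3$ and the same cone. Hence $\cI|_\Theta$ is its intersection complex, and the groups $IH^8(\Theta,\bZ)$ form a local system on $\cB$. The link has no torsion in its cohomology, so Poincar\'e duality holds over $\bZ$ \cite{GS}. That is, the lattice
\[
I=IH^8(\Theta,\bZ)/\text{torsion}
\]
is unimodular.

\subsection{The Hecke correspondence}\label{sec:hecke}
Fix $x\in C$. Let $\fP$ be the stack of pairs $(E,\ell)$, where $E\in\fM$ and $\ell\subset E_x$ is a line. Put $Q=E_x/\ell$ and $E'=\ker(E\to Q)$. Let $\fM'$ be the stack of bundles with determinant $\cO(-x)$, and let $\cL'=\det R\Gamma(E')^{-1}$. The projections $q\colon\fP\to\fM$ and $q'\colon\fP\to\fM'$ are $\bP^1$-bundles, and
\begin{equation}\label{eq:hecke}
\cL'=\cL\otimes Q,\qquad \omega:=\omega_q=Q^{-2},\qquad\omega_{q'}=Q^2 .
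\end{equation}
In particular, $\cL$ has degree $1$ on the fibers of $q'$.

Call $(E,\ell)$ \emph{stable} if $E'$ is stable. Equivalently, $E$ is semistable and no line subbundle of degree $0$ passes through $\ell$. Stable pairs form a smooth projective tenfold $P$ with two morphisms
\[
N\xleftarrow{\ p\ }P\xrightarrow{\ \pi\ }Z .
\]
Here $N$ is the moduli space of stable bundles with determinant $\cO(-x)$. The map $p$ is a $\bP^1$-bundle, and $\pi$ is a smooth $\bP^1$-fibration over $Z^s$. The bundle $\cL'^2$ is the ample generator of $\Pic N$. We have $\omega_P=\omega(-4)=\cL^{-2}\otimes\cL'^{-2}$, so $P$ is Fano and $H^i(P,\cL)=0$ for $i>0$. Also $H^0(P,\cL)=H^0(Z,\cL)$.

Narasimhan and Ramanan \cite{NR} prove that $H^0(N,T_N)=H^0(N,\ad E'_x)=0$. They also prove that the Kodaira--Spencer maps $H^1(C,T_C)\to H^1(N,T_N)$ and $T_xC\to H^1(N,\ad E'_x)$ are isomorphisms. Since $Rp_*T_p=\ad E'_x$, it follows that
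\begin{equation}\label{eq:NR}
H^0(P,T_P)=0,\qquad H^1(C,T_C(-x))\xrightarrow{\ \sim\ }H^1(P,T_P)\cong\bC^{10},
\end{equation}
where the arrow is the Kodaira--Spencer map for deformations of $(C,x)$.

We now describe $\pi$ over $K$. If $(E,\ell)$ is stable and $M\subset E$ has degree $0$, then $(E,\ell)$ is given by a nonzero class in $H^1(M^2(-x))\cong\bC^4$. Conversely, every such class gives a stable pair. We get a $\bP^3$-bundle $\rho\colon\Sigma\to J$ and a map $g\colon\Sigma\to P$ onto $\pi^{-1}(K)$, with $\pi g=\kappa\rho$.

In the model (L1), the line $\ell$ adds a coordinate $z\in\bP^1$ of weight $1$. One component of the fiber of $\pi$ is $\{a_-=0,\ z\ne\infty,\ (a_+,z)\neq0\}/\bG_m$, and the other is obtained by symmetry. Inside the sixfold $y=0$, these are two copies of $\bP^3$ with normal bundle $\cO(-1)^{\oplus3}$, meeting transversally at one point. Their intersection matrix is
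\begin{equation}\label{eq:matrix}
\begin{pmatrix}-1&1\\1&-1\end{pmatrix}.
\end{equation}

\begin{lem}\label{lem:decomp}
There is a decomposition
\[
R\pi_*\bQ_P\cong\cI_\bQ\oplus\cI_\bQ[-2]\oplus(\kappa_*\bQ_J)^-[-6],
\]
where the superscript denotes the anti-invariant part under $-1$. The groups $IH^7(Z)$, $IH^8(Z)$, $IH^9(Z)$ have dimensions $8$, $30$, $16$.
\end{lem}
\begin{proof}
By the decomposition theorem \cite{BBD}, the first two summands occur, and the others are supported on $K$. Over $K\smallsetminus K_0$, the fibers of $\pi$ have Betti numbers $1,2,2,2$ in degrees $0,2,4,6$. The stalks of $\cI_\bQ$ have rank one in degrees $0,2,4$. What remains is a local system of rank one in degree $6$.

Exchanging $M$ and $M^{-1}$ swaps the two components of the fiber. By \eqref{eq:ICstack}, it acts trivially on the degree $4$ stalk $H^4(B\bG_m)$. So the remaining local system is the anti-invariant one. A summand supported at a point would contribute in some degree $\ge10$, which is impossible because the fibers have dimension at most $3$.

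The Poincar\'e polynomial of $N$ is
\[
\frac{(1+t^3)^8-t^8(1+t)^8}{(1-t^2)(1-t^4)}=\dots+16t^7+30t^8+64t^9+\cdots .
\]
That of $IH^*(Z)$ is obtained by subtracting $(8t^7+56t^9+\cdots)/(1+t^2)=8t^7+48t^9+\cdots$. These Betti numbers were first computed in \cite{kirwan}.
\end{proof}

For transversal $\Theta$, the divisor $D=\pi^{-1}(\Theta)\subset P$ is smooth. Restrict the decomposition to $\Theta$, and apply the weak Lefschetz theorem to $\Theta\subset Z$ and to $\kappa^{-1}(\Theta)\subset J$. We find that $H^8(P)$ injects into $H^8(D)$, and that
\begin{equation}\label{eq:VD}
V_\Theta\cong H^8(D)/H^8(P).
\end{equation}
This isomorphism is induced by the inclusion of the lowest perverse cohomology sheaf. It is therefore an isomorphism of variations of Hodge structure \cite{saito}.

In the same way, $W:=\ker(H^9(P)\to H^9(D))$ is the kernel of $IH^9(Z)\to IH^9(\Theta)$. This map is onto, because $IH^9(\Theta)=h\cdot IH^7(\Theta)\cong IH^7(Z)$. So the mixed Hodge structure of $P\smallsetminus D$ sits in an exact sequence
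\begin{equation}\label{eq:MHS}
0\to V_\Theta\to H^9_c(P\smallsetminus D)\to W\to0,\qquad\dim W=8,
\end{equation}
with $W$ pure of weight $9$.

\section{A vanishing theorem}\label{sec:vanishing}

In this section and the next, $C$ has no vanishing thetanull. A complex is \emph{acyclic} if all its cohomology groups vanish.

\begin{prop}\label{prop:vanishing}\leavevmode
\begin{enumerate}
\item The bundle $\Omega_P^k(-m)$ is acyclic if $m=1$ and $k\le3$, or if $m\in\{2,3\}$ and $k\le2$.
\item $H^i(P,\Omega^4_P(-1))=0$ for $i\le6$.
\item $H^i(P,\Omega^3_P(-2))=0$ for $i\le6$, and $h^7(P,\Omega_P^3(-2))\le120$.
\end{enumerate}
\end{prop}

We first prove a vanishing statement on the whole stack $\fP$, and then remove the unstable strata. On a stack, $T$ and $\Omega$ denote the tangent and cotangent complexes, and exterior powers are derived.

\subsection{Acyclicity on the stack}

\begin{lem}\label{lem:stack}
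For all $k\ge0$, the complexes $\Omega^k_\fP(-1)$, $\Omega^k_\fP(-2)$ and $\bigwedge^kT_\fP\otimes\omega(-1)$ are acyclic on $\fP$.
\end{lem}
\begin{proof}
Use the relative cotangent sequence of $q$, together with $Rq_*\cO=\cO$ and $Rq_*\omega=\cO[-1]$. Since exterior powers are summands of tensor powers, it suffices to show that $\Omega_\fM^{\otimes k}(-m)$ and $T_\fM^{\otimes k}(-m)$ are acyclic for $m=1,2$.

We have $T_\fM=R\Gamma(C,\ad E)[1]$ and $\Omega_\fM=R\Gamma(C,\ad E\otimes\omega_C)$. So, up to shift, both tensor powers are direct images of a vector bundle $G$ on $\fM\times C^k$. It is the external product of $k$ copies of $\ad E$, twisted by a line bundle from $C^k$. By a \v Cech argument, it suffices to show that $G(-m)$ is acyclic on $\fM\times S$, for every $y\in C$ and every open $S\subset(C\smallsetminus\{y\})^k$.

Use the Hecke correspondence at the point $y$. Away from $y$ we have $\ad E=\ad E'$, so $q^*G=q'^*G'$ for a vector bundle $G'$ on $\fM'\times S$. The case $m=1$ follows, since $\cL^{-1}$ has degree $-1$ on the fibers of $q'$.

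For $m=2$, \eqref{eq:hecke} gives $\cL^{-2}=\cL'^{-2}\otimes\omega_{q'}$ and $\cL'^{-2}=\cL^{-2}\otimes\omega_q$. Hence
\[
H^i(\fM\times S,G\otimes\cL^{-2})\cong H^{i-1}(\fM'\times S,G'\otimes\cL'^{-2})\cong H^{i-2}(\fM\times S,G\otimes\cL^{-2}).
\]
These groups vanish in negative degrees, and therefore in all degrees.
\end{proof}

\subsection{The unstable strata}
An unstable pair $(E,\ell)$ has a unique destabilizing line subbundle $M$. Put $d=\deg M$. Put $\epsilon=1$ if $\ell=M_x$, and $\epsilon=0$ otherwise. Then $d\ge0$ and $d+\epsilon\ge1$. The pairs with given $(d,\epsilon)$ form a smooth Harder--Narasimhan stratum $\fS_n\subset\fP$, with normal bundle and codimension
\[
\cN=H^1(C,M^{-2}(-\epsilon x)),\qquad n=2d+\epsilon+3\ge4 .
\]
The stratum retracts onto the stack $\fZ_n=\Pic^d(C)\times B\bG_m$ of split pairs.

We normalize weights on $\fZ_n$ so that $M^{-2}$ has weight $1$. Then $\cL$ has weight $d$, and $\omega$ has weight $\pm1$. The complexes $T_\fP$ and $T_\fM$ have weights $-1,0,1$, and the weight $1$ part of $T_\fP$ is $\cN$.

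Let $F$ be a perfect complex on $\fP$. Its local cohomology along $\fS_n$ is computed by the weight zero part of
\[
F|_{\fZ_n}\otimes\det\cN\otimes\Sym\cN\otimes\Sym(\cN')^\vee[-n],
\]
where $\cN'$ is the weight $-1$ part of $T_\fP$; see \cite[\S2]{teleman} and \cite[\S1]{TW}. Indeed, the local cohomology sheaf of $\cO$ is filtered with quotients $\det\cN\otimes\Sym^i\cN$, and $\Sym(\cN')^\vee$ is the direct image of $\cO_{\fS_n}$. Apart from their constant terms, the two symmetric algebras have positive weights. We will use two consequences.
\begin{enumerate}
\item[(W1)] If all weights of $F|_{\fZ_n}$ are $>-n$, the local cohomology along $\fS_n$ vanishes.
\item[(W2)] If the lowest weight is $-n$, with weight space $F_{-n}$, the local cohomology is $R\Gamma(\Pic^d(C),F_{-n}\otimes\det\cN)[-n]$.
\end{enumerate}
In each degree, only finitely many strata contribute. If $F$ is acyclic on $\fP$, then $H^i(P,F)$ is the local cohomology of the unstable locus in degree $i+1$.

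\subsection{Proof of Proposition~\ref{prop:vanishing}}
The lowest weight of $\Omega^k_\fP(-m)$ is at least $-k-md$. For $k\le n$, the corresponding weight space is $\bigwedge^k\cN^\vee(-m)$.

\smallskip\noindent(1) We have $n-k-d=d+\epsilon+3-k>0$ for $k\le3$, and $n-k-2d=\epsilon+3-k>0$ for $k\le2$. So the cases $m=1,2$ follow from (W1) and Lemma~\ref{lem:stack}. The Serre dual of $\Omega_P^k(-3)$ is $\bigwedge^kT_P\otimes\omega(-1)$. Its weights are at least $-k-1-d$, and $n-k-1-d=d+\epsilon+2-k>0$ for $k\le2$. The same argument applies.

\smallskip\noindent(2) Here $n-4-d=d+\epsilon-1$, so only the strata $n=4$ and $n=5$ contribute. Let $\mathbf M$ be a normalized Poincar\'e bundle on $C\times\Pic^d(C)$. On $\Pic^d(C)$, the bundle $\cL$ is numerically $2\theta$.

For $n=4$, (W2) gives the cohomology of $\cL^{-1}$ on $J$, which lies in degree $4$. For $n=5$, it gives
\[
H^i(\Pic^1(C),\cN\otimes\cL^{-1})=H^{i+1}(C\times\Pic^1(C),\mathbf M^{-2}\otimes\cL^{-1}).
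\]
This vanishes for $i\le2$, because the line bundle is anti-ample on each $\{y\}\times\Pic^1(C)$. In both cases the local cohomology lies in degrees $\ge8$.

\smallskip\noindent(3) The strata that contribute are those with $\epsilon=0$ and $d\ge1$. We must compute the cohomology of
\[
G_d=\textstyle\bigwedge^3\cN^\vee\otimes\det\cN\otimes\cL^{-2}\quad\text{on }\Pic^d(C).
\]
Write $\lambda=\det R\Gamma(C,-)$. For a divisor $\Delta=\sum n_yy$ on $C$, write $\mathbf M_\Delta=\bigotimes\mathbf M_y^{n_y}$. We have
\[
\cL^{-1}=\lambda(\mathbf M)\otimes\lambda(\mathbf M^{-1}),\qquad
\det\cN^\vee=\lambda(\mathbf M^{-2})=\lambda(\mathbf M^{-1})^3\otimes\lambda(\mathbf M).
\]
The last equality is the theorem of the cube for $\lambda$. Serre duality gives $\lambda(\mathbf M^{-1})=\lambda(\mathbf M)\otimes\mathbf M_{K_C}$, where $K_C$ is a canonical divisor. Hence $\det\cN\otimes\cL^{-2}=\mathbf M_{K_C}^{-1}$.

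Next, $\cN^\vee=R\Gamma(C,\omega_C\otimes\mathbf M^2)$. So $\bigwedge^3\cN^\vee$ is the derived direct image of a line bundle on $C^{(3)}\times\Pic^d(C)$ whose restriction to $\{\Delta\}\times\Pic^d(C)$ is $\mathbf M_{2\Delta}$. Therefore $G_d$ is the derived direct image of a line bundle whose restriction is $\mathbf M_{2\Delta-K_C}$. Up to a twist from $C^{(3)}$, this is the pullback of the Poincar\'e bundle of $J$ under
\[
f\colon C^{(3)}\to J,\qquad\Delta\mapsto\cO(2\Delta-K_C).
\]
Push forward to $C^{(3)}$ instead. By base change, we get a line bundle tensored with $Lf^*\cO_0[-4]$, where $\cO_0$ is the skyscraper sheaf at the origin.

Since $C$ has no vanishing thetanull, $f^{-1}(0)$ consists of the $120$ odd theta characteristics, and $f$ is an immersion at these points. Near each of them, $Lf^*\cO_0$ is the Koszul complex of four functions generating the maximal ideal of a smooth threefold. It has one-dimensional cohomology in degrees $-1$ and $0$, and no other cohomology.

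So $G_d$ has cohomology only in degrees $3$ and $4$, of dimension $120$ in each. The local cohomology along $\fS_{2d+3}$ thus lies in degrees $2d+6$ and $2d+7$. Nothing occurs below degree $8$, and only $d=1$ contributes in degree $8$. \qed

\section{Hodge numbers and the period map}\label{sec:hodge}

Fix a transversal $\Theta$ with equation $s$, and put
\[
H^i_{k,m}=H^i\bigl(P,\Omega^k_P(\log D)(-m)\bigr),\qquad T_{\log}=T_P(-\log D).
\]
Then $\Gr_F^kH^9_c(P\smallsetminus D)=H^{9-k}_{k,1}$. As $(C,x,\Theta)$ varies, the graded pieces of the Gauss--Manin connection are given by contraction with the Kodaira--Spencer class in $H^1(P,T_{\log})$ \cite{usui}.

Let $0\to\cO\to\cA\to T_P\to0$ be the Atiyah extension of $\cL$. Since $D$ is smooth, applying differential operators to $s$ gives an exact sequence
\begin{equation}\label{eq:atiyah}
0\to T_{\log}\to\cA\to\cL\to0 .
\end{equation}
The bundle $\widetilde\Omega^k=\bigwedge^k\cA^\vee$ therefore fits into exact sequences
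\begin{gather}
0\to\Omega_P^k\to\widetilde\Omega^k\to\Omega_P^{k-1}\to0,\label{eq:seq1}\\
0\to\Omega_P^{k-1}(\log D)(-1)\to\widetilde\Omega^k\to\Omega^k_P(\log D)\to0.\label{eq:seq2}
\end{gather}
The connecting maps $\partial\colon H^i_{k,m}\to H^{i+1}_{k-1,m+1}$ of \eqref{eq:seq2} are contractions with the class of \eqref{eq:atiyah}. So they commute up to sign with contraction by any element of $H^1(P,T_{\log})$.

\subsection{Reduction to forms of degree at most one}

\begin{prop}\label{prop:reduction}
We have $H^{9-k}_{k,1}=0$ for $k\le2$, and $\partial^3$ gives isomorphisms
\[
H^6_{3,1}\cong H^9(P,\cL^{-4}),\qquad H^5_{4,1}\cong H^8_{1,4}.
\]
\end{prop}
\begin{proof}
By Proposition~\ref{prop:vanishing} and \eqref{eq:seq1}, the bundle $\widetilde\Omega^k(-m)$ is acyclic in the range of Proposition~\ref{prop:vanishing}(1). Moreover
\[
H^5(\widetilde\Omega^4(-1))=H^6(\widetilde\Omega^4(-1))=H^6(\widetilde\Omega^3(-2))=0.
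\]
This proves everything except the surjectivity of $\partial\colon H^6_{3,2}\to H^7_{2,3}$. Since $\Omega_P^2(-2)$ is acyclic, that surjectivity is equivalent to the injectivity of
\[
\nu\colon H^7(P,\Omega_P^3(-2))\to H^7_{3,2}.
\]
The source has dimension at most $120$. We show that $\nu$ has rank at least $120$.

Consider the Gysin map of $g\colon\Sigma\to P$, followed by restriction to relative forms on $\rho\colon\Sigma\to J$:
\[
\kappa_*\cO_J=R\pi_*Rg_*\cO_\Sigma\to R\pi_*\Omega^3_P[3]\to\kappa_*R\rho_*\Omega^3_{\Sigma/J}[3]=\kappa_*\cO_J .
\]
The composite is an endomorphism of a torsion-free sheaf on $K$. Over $K\smallsetminus K_0$ it is given by the intersection matrix \eqref{eq:matrix}. So it equals $(-1)^*-\mathrm{id}$.

Twist by $\cL^{-2}$ and take $H^4$. We obtain an endomorphism of $H^4(J,\cO(-4\theta))$ that factors through $H^7(P,\Omega_P^3(-2))$. Its rank is the number of odd sections of $\cO(4\theta)$, namely $(256-16)/2=120$. Finally, $g^{-1}(D)$ is the pullback of a smooth divisor on $J$. Hence $g^*\Omega_P^3\to\Omega^3_{\Sigma/J}$ factors through $g^*\Omega^3_P(\log D)$, and our endomorphism factors through $\nu$.
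\end{proof}

\subsection{Deformations}
By Serre duality, $H^9(P,\cL^{-4})$ is dual to $H^1(P,\omega)$, and $H^8_{1,4}$ is dual to $H^2(P,T_{\log}\otimes\omega)$.

\begin{prop}\label{prop:deformations}\leavevmode
\begin{enumerate}
\item $H^1(P,\omega)$ is one-dimensional. Let $e$ be a generator.
\item Every class in $H^1(P,T_{\log})$ is the Kodaira--Spencer class of a deformation of $(C,x,\Theta)$.
\item The map $\cup\,e\colon H^1(P,T_{\log})\to H^2(P,T_{\log}\otimes\omega)$ is onto, and its target has dimension $24$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\bT=q^*T_\fM$, so that there is a triangle $\omega^{-1}\to T_P\to\bT$ on $P$. Let $F$ be one of $\cO$, $\cL$, $\bT$. On every stratum, $F$ and $F\otimes\omega$ have weights $\ge-2$. By (W1), their cohomology on $P$ equals their cohomology on $\fP$. Since $Rq_*\omega=\cO[-1]$, the relative Euler class $e\in H^1(\fP,\omega)$ gives isomorphisms
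\begin{equation}\label{eq:cupe}
\cup\,e\colon H^i(P,F)\xrightarrow{\ \sim\ }H^{i+1}(P,F\otimes\omega).
\end{equation}
Taking $F=\cO$ proves (1), and shows that $\omega$ has no other cohomology.

We have $H^0(\cA)=\bC$ and $H^1(\cA)=H^1(T_P)$. So \eqref{eq:atiyah} gives
\begin{equation}\label{eq:row1}
0\to H^0(\cL)/\bC s\to H^1(T_{\log})\to H^1(T_P)\to0 .
\end{equation}
Together with \eqref{eq:NR}, this proves (2).

By \eqref{eq:hecke}, $\omega^{-1}$ is the relative canonical bundle of $p$. Its only cohomology is therefore $H^1(\omega^{-1})=\bC$, and we get
\[
0\to H^0(\bT)\to\bC\to H^1(T_P)\to H^1(\bT)\to0 .
\]
Moving $x$ on the fixed curve $C$ deforms $\fP$ over the fixed stack $\fM$. The corresponding class in $H^1(T_P)$ is nonzero by \eqref{eq:NR}, and it maps to zero in $H^1(\bT)$. Hence $H^0(\bT)=0$ and $h^1(\bT)=9$.

The triangle $\cO\to T_P\otimes\omega\to\bT\otimes\omega$ and \eqref{eq:cupe} now show that $H^1(T_P\otimes\omega)=0$ and $H^2(T_P\otimes\omega)\cong H^1(\bT)$. They also show that $\cup\,e\colon H^1(T_P)\to H^2(T_P\otimes\omega)$ is onto. It follows that $H^1(\cA\otimes\omega)$ is spanned by the image of $e$, and that $H^2(\cA\otimes\omega)=H^2(T_P\otimes\omega)$. So \eqref{eq:atiyah} and \eqref{eq:cupe} give
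\[
0\to H^0(\cL)/\bC s\to H^2(T_{\log}\otimes\omega)\to H^2(T_P\otimes\omega)\to0 .
\]
The middle term has dimension $15+9=24$. Cup product with $e$ maps \eqref{eq:row1} to this sequence and is onto on both ends. This proves (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}(1) and (2)}
By Propositions~\ref{prop:reduction} and~\ref{prop:deformations}, the space $\Gr_F^kH^9_c(P\smallsetminus D)$ has dimension $0$ for $k\le2$, dimension $1$ for $k=3$, and dimension $24$ for $k=4$.

Let $0\ne\xi\in\Gr_F^4$. Then $\partial^3\xi\in H^8_{1,4}$ is nonzero. By Proposition~\ref{prop:deformations}, there is a Kodaira--Spencer class $\tau$ such that $\tau\cup e$ pairs nontrivially with $\partial^3\xi$. This means that $\partial^3(\tau\lrcorner\,\xi)=\pm\,\tau\lrcorner\,\partial^3\xi$ is nonzero. We have shown:
\begin{equation}\label{eq:nondeg}
\text{for each $0\neq\xi\in\Gr_F^4$, some deformation $\tau$ of $(C,x,\Theta)$ has $\tau\lrcorner\,\xi\ne0$.}
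\end{equation}

Now use \eqref{eq:MHS}. Hodge symmetry gives $h^{4,5}(W)\le4$, so $h^{4,4}(V_\Theta)\ge20$. Since $V$ is a subvariation, contraction with $\tau$ maps $V_\Theta^{4,4}$ to $V_\Theta^{3,5}$. By \eqref{eq:nondeg}, $V_\Theta^{3,5}\neq0$, so it is all of $\Gr_F^3$. Hence $W$ has only the types $(4,5)$ and $(5,4)$, and $h^{4,4}(V_\Theta)=24-4=20$. Hodge numbers are constant on $\cB$, so (1) follows.

The variation $V$ does not depend on $x$. Statement \eqref{eq:nondeg} therefore says that the transpose of the differential
\[
T_{(C,\Theta)}\cB\to\Hom(V_\Theta^{4,4},V_\Theta^{3,5})
\]
is injective. This proves (2). \qed

\section{The lattice}\label{sec:lattice}

The space $V_\Theta$ consists of primitive classes. By the Hodge--Riemann relations, it has signature $(20,2)$. Inside the unimodular lattice $I$, put
\[
A=I\cap IH^8(Z),\qquad V_\bZ=I\cap V_\Theta .
\]
These are orthogonal complements of each other. Let $\Gamma$ be the image of $\pi_1(\cB)$ in $O(I)$. We obtain information on $V_\bZ$ by computing in $A$.

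\subsection{Classes coming from $Z$}
The bundle $\ad E_x$ descends to $Z^s$. This gives a class $\beta=-c_2(\ad E_x)\in H^4(Z^s,\bZ)=IH^4(Z,\bZ)$.

Let $\psi_1,\dots,\psi_8$ be the basis of $H^3(N,\bZ)$ attached to a symplectic basis of $H^1(C,\bZ)$, as in \cite{thaddeus}. These classes are K\"unneth components of $\frac14c_2(\ad E')$. On $P$ they agree with the corresponding components of $\frac14c_2(\ad E)$, because $E=E'$ away from $x$. Since $H^1(Z^s,\bZ)=0$, the Leray spectral sequence of $\pi$ shows that they descend to $H^3(Z^s,\bZ)$. On $Z^\circ$ we have $R^3j_*\bZ=0$, so they lie in the hypercohomology of $\tau_{\le2}Rj_*\bZ$. Their products $\psi_i\psi_j$ therefore lie in $IH^6(Z,\bZ)$. We obtain $30$ elements
\begin{equation}\label{eq:classes}
h^4,\qquad h^2\beta,\qquad h\psi_i\psi_j\quad(i<j)
\end{equation}
of $A$. The map to $H^8(\fM^\circ)$ given by \eqref{eq:ICstack} sends them to the tautological classes with the same names. Put $\eta_i=\psi_i\psi_{i+4}$ for $1\le i\le4$.

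\begin{lem}\label{lem:gram}
The classes \eqref{eq:classes} form a basis of $A_\bQ$. The lattice $A_0$ that they span is the orthogonal sum of $U^{\oplus12}$ and the lattice with basis $h^4,h^2\beta,h\eta_1,\dots,h\eta_4$ and Gram matrix
\[
\begin{pmatrix}
96&-56&4&4&4&4\\
-56&80&-8&-8&-8&-8\\
4&-8&0&1&1&1\\
4&-8&1&0&1&1\\
4&-8&1&1&0&1\\
4&-8&1&1&1&0
\end{pmatrix}.
\]
\end{lem}
\begin{proof}
Let $u=c_1(Q)$. It has degree $1$ on the general fiber of $\pi$. By \eqref{eq:ICstack}, classes $a,b\in IH^8(\Theta)$ can be pulled back to $D$, and we claim that $(a,b)=\int_Dab\,u$. Both sides are induced by morphisms from $\cI_\bQ|_\Theta$ to its shifted Verdier dual. These agree on the smooth locus, hence everywhere. For the classes \eqref{eq:classes}, we thus have $(a,b)=\int_Pab\,hu$. Compare \cite{JKKW}.

Let $\alpha$ be the ample generator of $H^2(N,\bZ)$. By \eqref{eq:hecke}, we have $h=\frac\alpha2-u$, $u^2=\frac\beta4$ and $p_*u=-1$. Thaddeus \cite{thaddeus} proves that a monomial in $\alpha,\beta,\psi_i$ integrates to zero on $N$ unless its $\psi$-part is, up to sign, a product of distinct $\eta_i$. For such a product, his formula in terms of Bernoulli numbers reads
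\[
\int_Ne^{\alpha/2}\Bigl(\frac\beta4\Bigr)^n\eta_{i_1}\cdots\eta_{i_k}
=\Bigl(-\frac12\Bigr)^{3-k}\,[z^{6-2k}]\,\frac{z^{2n+1}}{\sinh z},
\]
where $[z^i]$ extracts a coefficient. Since $p_*(ue^{-u})=-\cosh(\sqrt\beta/2)$, we get
\[
\int_Pe^hu\Bigl(\frac\beta4\Bigr)^n\eta_{i_1}\cdots\eta_{i_k}
=-\Bigl(-\frac12\Bigr)^{3-k}\,[z^{6-2k-2n}]\,z\coth z .
\]
The expansion $z\coth z=1+\frac{z^2}3-\frac{z^4}{45}+\frac{2z^6}{945}-\cdots$ gives the matrix.

Each of the other $24$ classes $h\psi_i\psi_j$ pairs to $\pm1$ with $h\psi_{i\pm4}\psi_{j\pm4}$, and to zero with all other classes \eqref{eq:classes}. They span $U^{\oplus12}$. The lower $4\times4$ block of the matrix has determinant $-3$, and its Schur complement is
\begin{equation}\label{eq:schur}
\frac13\begin{pmatrix}224&-40\\-40&-16\end{pmatrix},\quad\text{of determinant }-24^2 .
\end{equation}
So the $30$ classes are independent. They form a basis by Lemma~\ref{lem:decomp}.
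\end{proof}

\begin{prop}\label{prop:rational}
The quadratic space $V_\Theta$ is isometric to $\Lambda_{\mathrm{cub}}\otimes\bQ$.
\end{prop}
\begin{proof}
Over $\bQ$, the form \eqref{eq:schur} is a hyperbolic plane. The lower $4\times4$ block has an orthogonal basis with squares $12,-4,-4,-4$. Hence
\[
A_\bQ\cong\langle1\rangle^{13}\oplus\langle-1\rangle^{16}\oplus\langle3\rangle .
\]
So $I$ is unimodular of signature $(34,18)$, and $I_\bQ\cong\langle1\rangle^{34}\oplus\langle-1\rangle^{18}$. Since $A_2\oplus\langle3\rangle$ has finite index in $\bZ^3$, the space $A_\bQ\oplus(\Lambda_{\mathrm{cub}}\otimes\bQ)$ is also isometric to $I_\bQ$. Witt's cancellation theorem gives the result.
\end{proof}

\subsection{An integral class}
The next proposition separates $\Lambda$ from $\Lambda_{\mathrm{cub}}$.

\begin{prop}\label{prop:sixth}
There is $\xi\in V_\bZ^\vee$ with $\xi^2\in\frac16+\bZ$.
\end{prop}
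\begin{proof}
We first show that $A$ is the image of $IH^8(Z,\bZ)$. The cokernel of $IH^8(Z,\bZ)\to IH^8(\Theta,\bZ)$ embeds in $H^9_c(Z\smallsetminus\Theta,\cI)$, so it suffices to show that this group is torsion-free. By Deligne's construction, the exceptional pullback of $\cI$ to $K\smallsetminus K_0$ lies in degrees $\ge6$, and its exceptional pullback to $K_0$ lies in degrees $\ge10$. Hence $\cI[9]\otimes^L\mathbb F_l$ lies in perverse degrees $\ge0$ for every prime $l$. Artin vanishing on the affine variety $Z\smallsetminus\Theta$ gives $H^8_c(Z\smallsetminus\Theta,\cI\otimes^L\mathbb F_l)=0$. So there is no $l$-torsion in degree $9$.

Choose $M\in\Pic^1(C)$ with $h^0(M^2)=0$. The nonsplit extensions
\[
0\to M^{-1}\to E\to M\to0
\]
are semistable and are parametrized by $\bP^4=\bP H^1(M^{-2})$. Such an extension is strictly semistable exactly when some $M(-y)$ lifts to $E$. These extensions form the curve $C\subset\bP^4$, embedded by $|\omega_C\otimes M^2|$. No $M(-y)$ has trivial square, so we get a morphism $\phi\colon\bP^4\to Z^\circ$ with $\phi^{-1}(K)=C$.

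Let $j'$ be the inclusion of $\bP^4\smallsetminus C$. Since $C$ is smooth of codimension $3$, we have $\tau_{\le4}Rj'_*\bZ=\bZ$. So there is a unique morphism $\phi^*\cI\to\bZ_{\bP^4}$ extending the identity of $\bZ$ on $\bP^4\smallsetminus C$. It gives a linear form $IH^8(Z,\bZ)\to H^8(\bP^4,\bZ)=\bZ$, and hence an element $\gamma\in A^\vee$.

By uniqueness, $\gamma$ can be computed rationally through \eqref{eq:ICstack}, using the universal extension of $M$ by $M^{-1}\boxtimes\cO(1)$. If $\zeta$ is the hyperplane class of $\bP^4$, then $h$, $\beta$ and $\psi_i$ pull back to $\zeta$, $\zeta^2$ and $0$. Thus
\[
(\gamma,h^4)=(\gamma,h^2\beta)=1,\qquad(\gamma,h\psi_i\psi_j)=0 .
\]
Solving these equations with Lemma~\ref{lem:gram} gives
\[
\gamma=-\frac1{72}\Bigl(h^4+11\,h^2\beta+28\sum_ih\eta_i\Bigr),\qquad\gamma^2=-\frac{1+11}{72}=-\frac16 .
\]
Since $I$ is unimodular and $A$ is primitive, there is $\xi\in V_\bZ^\vee$ with $\gamma+\xi\in I$. Then $\xi^2-\frac16$ is an integer.
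\end{proof}

\subsection{Monodromy}
Let $V_{\mathrm{ev}}\subset V_\bZ$ be the sublattice of vectors of even square. It has index at most two.

\begin{prop}\label{prop:monodromy}
The group $\Gamma$ acts trivially on $V_{\mathrm{ev}}^\vee/V_{\mathrm{ev}}$.
\end{prop}
\begin{proof}
Let $G$ be the image of $\Gamma$ in the automorphism group of $V_{\mathrm{ev}}^\vee/V_{\mathrm{ev}}$. We show that $G$ is both solvable and perfect.

\smallskip\noindent\emph{Step 1: $G$ is solvable.}
The group $\Gamma$ fixes $h$ and $\beta$, and acts on the $\psi_i$ through $\mathrm{Sp}_8(\bZ)$. So it preserves $A_0$ and fixes $\sum h\eta_i$. Let $v\in A_0^\vee$. By Lemma~\ref{lem:gram}, the coordinates of $v$ in $U^{\oplus12}$ are integers. Pairing with $h\eta_i-h\eta_j$ shows that its coefficients on the $h\eta_i$ are congruent modulo $\bZ$. Hence $v$ is the sum of an element of $A_0$ and an invariant vector.

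So $\Gamma$ acts trivially on $A_0^\vee/A_0$, and therefore on $A^\vee/A\cong V_\bZ^\vee/V_\bZ$. It then acts trivially on each quotient of the filtration
\[
V_{\mathrm{ev}}\subset V_\bZ\subset V_\bZ^\vee\subset V_{\mathrm{ev}}^\vee,
\]
since the outer two have order at most two. Thus $G$ is solvable.

\smallskip\noindent\emph{Step 2: loops around the discriminant act trivially.}
Fix a general curve $C$. The non-transversal members of $|\cL|$ form the union of the dual varieties of $Z$, of $K$, and of the points of $K_0$. These are distinct by biduality. Let $s$ be a general point of one of them, assumed to be a hypersurface. Then $s$ fails to be transversal at a single point $z$, and it is a general hyperplane tangent to the stratum of $z$. Since $\cL$ is very ample, $s$ gives a general conormal vector to that stratum in the Zariski cotangent space of $Z$ at $z$.

If $z\in Z^s$, the divisor has a node at $z$. The monodromy is the Picard--Lefschetz reflection in a class $\delta\in I$ with $\delta^2=2$. It fixes $A$, so $\delta\in V_{\mathrm{ev}}$. Such a reflection acts trivially on $V_{\mathrm{ev}}^\vee/V_{\mathrm{ev}}$.

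In the two other cases, we claim that the divisor $\{s=0\}\subset P$ has at most isolated singularities. Its Milnor fibers then have reduced cohomology only in degree $9$. So the monodromy is trivial on $H^8(D)$, and on $V_\Theta$ by \eqref{eq:VD}. The singular points lie over $z$, and we use the local models to find them.

If $z\in K\smallsetminus K_0$, then $s=a_+^tBa_-$ modulo the square of the maximal ideal of $z$, with $B$ an invertible matrix. On the fiber over $z$, the differential of $s$ vanishes only where $a_+=a_-=0$. This is a single point of $P$.

If $z\in K_0$, a stable pair over $z$ has a nonsplit underlying bundle. In (L2), this is a point $n\otimes v\neq0$ with $n$ nilpotent. The cubic invariants have zero differential there. The quadratic part of $s$ is $\sum B_{ij}\operatorname{tr}(A_iA_j)$ with $B$ nondegenerate, and its differential at $n\otimes v$ is $2n\otimes Bv\ne0$. So the divisor is smooth. This proves the claim.

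\smallskip\noindent\emph{Step 3: $G$ is perfect.}
Let $\overline\cB\supset\cB$ be the $\bP^{15}$-bundle of all theta divisors over the space of curves without automorphisms. Curves with automorphisms have codimension $2$ in genus $4$, so $\pi_1(\overline\cB)$ is the mapping class group of genus $4$. Every fiber of $\overline\cB$ meets $\cB$. Hence the kernel of the surjection $\pi_1(\cB)\to\pi_1(\overline\cB)$ is normally generated by the loops of Step 2. So $G$ is a quotient of the mapping class group, which is perfect \cite{powell}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thmB}(3)]
Let $a=6\xi$, with $\xi$ as in Proposition~\ref{prop:sixth}. Then $a^2\in6+36\bZ$ and $(a,V_{\mathrm{ev}})\subset6\bZ$. So $V_{\mathrm{ev}}+\bZ a$ is an even lattice. Choose a maximal even lattice $\Lambda'\subset V_\Theta$ containing it.

Maximal even lattices in a rational quadratic space form a single genus \cite[91:2]{omeara}. The lattice $\Lambda_{\mathrm{cub}}$ is maximal, having discriminant $3$, and it is unique in its genus \cite{nikulin}. By Proposition~\ref{prop:rational}, $\Lambda'\cong\Lambda_{\mathrm{cub}}$. By Lemma~\ref{lem:index2},
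\[
\Lambda_\Theta=\{y\in\Lambda':(y,a)\in2\bZ\}
\]
is isometric to $\Lambda$. We have $V_{\mathrm{ev}}\subset\Lambda_\Theta\subset V_{\mathrm{ev}}^\vee$, so $\Gamma$ preserves $\Lambda_\Theta$ by Proposition~\ref{prop:monodromy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By parts (1) and (3) of Theorem~\ref{thmB}, the lattices $\Lambda_\Theta$ define a period map $\cB\to\cP$. It is algebraic by Borel's theorem \cite{borel}, and dominant by part (2). Since $\cM_6^{(1)}$ is open in $\cP$, we get the dominant rational map $\cB\dashrightarrow\cM_6^{(1)}$ announced in Theorem~\ref{thmB}. The variety $\cB$ is unirational, because the moduli space of curves of genus $4$ is.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
(1) This space is birational to $\cM_6^{(1)}$ by \cite{PRRS}.

(2) The quadratic form $\frac12a^2$ on $\Lambda_{\mathrm{cub}}/2$ has rank $22$ and Arf invariant $1$, so it takes the value $1$ exactly $2^{21}+2^{10}$ times. The lattice $\Lambda$ has a unique proper even overlattice. By Lemma~\ref{lem:index2}, $O(\Lambda_{\mathrm{cub}})$ therefore acts transitively on these classes, with stabilizer $O(\Lambda)$. By the Torelli theorem for cubic fourfolds \cite{voisin}, the moduli space of pairs $(Y,a)$ is birational to $\cP$.

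(3) The Mukai lattice contains $\Lambda$, with the opposite form, as the orthogonal complement of a primitive sublattice $\langle2\rangle\oplus\langle6\rangle$. Let $e_1,e_2$ be the basis of this sublattice, and let $v=re_1+te_2$. Then $v^2=2m-2$, and $v^\perp$ is the $K3^{[m]}$ lattice. Let $w=3te_1-re_2$ if $3\nmid r$, and let $w$ be one third of this vector if $3\mid r$. The class $w\in v^\perp$ is primitive, and its orthogonal complement in $v^\perp$ is $\Lambda$ up to sign. Its square is $6(m-1)$ or $\frac23(m-1)$, and its divisibility $\gamma$ is determined by $12\gamma^2=v^2w^2$. The monodromy group of this polarization contains the orientation preserving part of $\widetilde O(\Lambda)$ \cite{markman}. So the corresponding component of the moduli space is birational to $\cP$. The eightfolds correspond to $(r,t)=(0,1)$.
\end{proof}

\section{Final questions and comments}\label{sec:questions}

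By Corollary~\ref{corC}(2), a general pair $(C,\Theta)$ determines a cubic fourfold $Y$. The fibers of $\cB\dashrightarrow\cM_6^{(1)}$ have dimension $4$. On the other hand, the lines through a general point of $Y$ form a curve of genus $4$. This coincidence suggests a geometric description of the fibers.

\begin{QU}
Is the fiber of $\cB\dashrightarrow\cM_6^{(1)}$ through a general $(C,\Theta)$ a finite cover of an open subset of $Y$, in such a way that $C$ is the curve of lines through the corresponding point?
\end{QU}

Sink and Tevelev \cite{ST} show that, in genus $4$, a crepant noncommutative resolution of $Z$ has a semiorthogonal decomposition into four exceptional objects and four copies of the derived category of $C^{(2)}$. In view of \cite{kuznetsov} and Theorem~\ref{thmB}, we expect the induced resolution of $\Theta$ to contain a $K3$ category. This may be a way to pass from periods to equations.

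\begin{QU}
Can the fourfold attached to $(C,\Theta)$ be realized as a moduli space of sheaves on $\Theta$? Can its Coble type cubic be written down in terms of $C$ and the section $s\in H^0(Z,\cL)$?
\end{QU}

\end{document}
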